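\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Op}{\operatorname{Op}_h}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IS}{\mathbb{S}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title[Uniform delocalization of eigenfunctions on $\IS^2$]{Uniform delocalization of Schr\"odinger eigenfunctions on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, arbitrarily small potentials on the round two-sphere for which all normalized Schr\"odinger eigenfunctions have mass uniformly bounded from below on any given set of positive measure, and are uniformly bounded in $L^p$ for every $p<4$. This range of exponents is optimal. In particular, every quantum limit is equivalent to the area measure, and none of them charges a closed geodesic. The proof rests on an analysis of eigenfunctions near degenerate critical arcs of the Radon transform of the potential.
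\end{abstract}

\maketitle

\section{Introduction}

Two basic questions about eigenfunctions on a compact manifold are how strongly they can concentrate at high frequency, and whether they can become small on a fixed region. The answers are known in very few geometries. This article deals with Schr\"odinger operators on the unit sphere $\IS^2\subset\IR^3$, that is, with the solutions of
\begin{equation}\label{e:eigen}
-\Delta u+Vu=\lambda u,\qquad \|u\|_{L^2(\IS^2)}=1,
\end{equation}
where $V\in\mathcal{C}^\infty(\IS^2;\IR)$. Given an exponent $p>2$ and a set $A$, we are interested in the estimates
\begin{equation}\label{e:upper}
\|u\|_{L^p}\leq C_p
\end{equation}
and
\begin{equation}\label{e:lower}
\int_A|u(x)|^2dx\geq c_A>0,
\end{equation}
with constants that depend neither on $\lambda$ nor on the choice of $u$. When \eqref{e:lower} holds, one says that eigenfunctions are observable from $A$.

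For the Laplacian on the flat two-torus, Zygmund proved \eqref{e:upper} with $p=4$, and \eqref{e:lower} for every set of positive measure \cite{Zy74,Zy72}; see \cite{AM14,BBZ13,BZ19} for extensions to potentials and to the time-dependent equation. On negatively curved surfaces, \eqref{e:lower} holds for every nonempty open set by the work of Dyatlov--Jin and Dyatlov--Jin--Nonnenmacher \cite{DJ18,DJN22}. In the other direction, Toth and Zelditch asked whether boundedness of eigenfunctions characterizes flat manifolds \cite{TZ02}. For nonflat quantum integrable Laplacians with nondegenerate singularities, they showed that \eqref{e:upper} fails for all $p>2$ \cite{TZ03}.

The free Laplacian on the sphere is the standard example of concentration. Spherical harmonics saturate Sogge's $L^p$ bounds \cite{So88}, and every invariant probability measure of the geodesic flow arises as their limit \cite{JZ99}. Estimate \eqref{e:lower} holds for an open set which meets every great circle \cite{Le92}, and it fails as soon as the closure of $A$ misses one.

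A potential acts on this picture through its Radon transform. We label the oriented great circles by their normal vectors, writing $\gamma_\omega:=\IS^2\cap\omega^\perp$ for $\omega\in\IS^2$, and we set
$$\cI(V)(\omega):=\frac{1}{2\pi}\int_{\gamma_\omega}V.$$
Using the averaging method of Weinstein \cite{We77}, Maci\`a and Rivi\`ere proved that the quantum limits (the weak limits of $|u|^2dx$ as $\lambda\to+\infty$) are absolutely continuous, except for a part carried by the geodesics $\gamma_\omega$ such that $d\cI(V)(\omega)=0$ \cite{MR16}. They also showed that \eqref{e:lower} holds for an open set $A$ if every orbit of the Hamiltonian flow of $\cI(V)$ contains a geodesic which meets $A$ \cite{MR19}. Maci\`a then constructed potentials whose eigenfunctions are observable from arbitrarily small neighborhoods of a suitable pair of points \cite{Ma21}; see also the survey \cite{Ma22}. Concerning $L^p$ norms, Rivi\`ere obtained power improvements of Sogge's bounds near points satisfying a geometric condition on $\cI(V)$ \cite{Ri22}.

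These results leave open whether a smooth potential can make \eqref{e:lower} true for \emph{every} open set, or \eqref{e:upper} true for some $p>2$, or even whether it can remove all concentration on closed geodesics. The obstacle is that $\cI(V)$ always has critical points, and the Hamiltonian flow gives no information there. We answer the three questions affirmatively.

\begin{theo}\label{t:main}
There exists $V_0\in\mathcal{C}^\infty(\IS^2;\IR)$ with the following property. Let $V=\epsilon V_0+V_1$, where $\epsilon\in\IR\setminus\{0\}$ and where $V_1\in\mathcal{C}^\infty(\IS^2;\IR)$ is odd (possibly zero). Then:
\begin{enumerate}
\item for every $2\leq p<4$, there is $C_p$ such that all solutions of \eqref{e:eigen} satisfy \eqref{e:upper};
\item for every measurable $A\subset\IS^2$ of positive area, there is $c_A>0$ such that all solutions of \eqref{e:eigen} satisfy \eqref{e:lower}.
\end{enumerate}
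In particular, every quantum limit has a density which is positive almost everywhere and belongs to $L^q$ for all $q<2$.
\end{theo}

Thus both of Zygmund's theorems have a counterpart on the sphere, after an arbitrarily small smooth perturbation of the Laplacian. The range of exponents is sharp, as \eqref{e:upper} fails for $p=4$ whenever $\cI(V)$ is not constant (Proposition~\ref{p:four}). The phenomenon is a stationary one: for any smooth $V$, the Schr\"odinger group is not observable from an open set whose closure misses a great circle \cite{MR16,MR19}. We make no claim on spheres of higher dimension.

The Radon transform of $V_0$ is explicit. Its critical set consists of a closed curve and of two arcs, each of which is long enough to meet every great circle. One would prefer to use only nondegenerate critical circles, but the Euler characteristic of $\IS^2$ forbids this. At the ends of an arc, a smooth function necessarily degenerates to infinite order, and the main work is to show that eigenfunctions do not concentrate there.

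\subsection*{Organization of the article}
Section~\ref{s:statements} states two results on sequences of eigenfunctions attached to one level of $\cI(V)$. In Section~\ref{s:deduction} we construct $V_0$ and deduce Theorem~\ref{t:main} from them. They are proved in Section~\ref{s:proofs}. Appendix~\ref{a:sums} contains an estimate on oscillatory sums of spherical harmonics, and Appendix~\ref{a:calculus} gathers the symbolic calculus that we use.

\section{Regularity and propagation along level curves}\label{s:statements}

\subsection{Set-up and conventions}\label{ss:setup}

We write $F:=\cI(V)$. Let $\cH_k$ be the space of spherical harmonics of degree $k$ and let $\Pi_k$ be the projector onto it. Recall that
\begin{equation}\label{e:sup}
\|\psi\|_{L^\infty}\leq (2k+1)^{1/2}\|\psi\|_{L^2},\qquad\psi\in\cH_k.
\end{equation}
Consider a sequence of solutions of \eqref{e:eigen} with $\lambda\to+\infty$; we omit its index from the notation. By the min-max principle, $\lambda=k(k+1)+\mu$ with $k\in\mathbb{N}$ and $|\mu|\leq\|V\|_{L^\infty}$. We set
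$$h:=(k+1/2)^{-1},\qquad\psi:=\Pi_ku,$$
and we extract a subsequence along which $\mu$ converges to some $\mu_0$. Since
$$(l-k)(l+k+1)\Pi_lu=\Pi_l(\mu-V)u,$$
the bound \eqref{e:sup} and the Cauchy--Schwarz inequality give
\begin{equation}\label{e:u-psi}
\|u-\psi\|_{L^2}=\cO(h),\qquad\|u-\psi\|_{L^\infty}=\cO(h^{1/2}).
\end{equation}

\subsection{Measures on the space of geodesics}

Let $L=-ix\wedge\nabla$ be the angular momentum. For $b(\omega)=\int_{\IR^3}\check b(\theta)e^{i\theta\cdot\omega}d\theta$ in $\mathcal{C}_c^\infty(\IR^3)$, we define an operator on $\cH_k$ by
$$T(b):=\int_{\IR^3}\check b(\theta)e^{ih\theta\cdot L}d\theta.$$
The following facts are classical, and short proofs are given in Appendix~\ref{a:calculus}. Modulo $\cO(h)$ in operator norm, $T(b)$ only depends on the restriction of $b$ to $\IS^2$, so we use the same notation for $b\in\mathcal{C}^\infty(\IS^2)$. Still modulo $\cO(h)$,
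\begin{equation}\label{e:toeplitz}
T(1)=\mathrm{Id},\quad T(b)^*=T(\bar b),\quad T(b)T(b')=T(bb'),\quad\Pi_k\,b(x)\,\Pi_k=T(\cI(b)).
\end{equation}
Hence, after another extraction, there is a probability measure $\nu$ on $\IS^2$ such that $\langle T(b)\psi,\psi\rangle\to\int b\,d\nu$ for all $b$. By \eqref{e:u-psi} and \eqref{e:toeplitz},
\begin{equation}\label{e:limit}
\int_{\IS^2}b|u|^2dx\longrightarrow\int_{\IS^2}\cI(b)\,d\nu,\qquad\text{and}\qquad T(F-\mu)\psi=\cO_{L^2}(h).
\end{equation}
In particular, $\nu$ is supported in $\{F=\mu_0\}$.

\subsection{Main results}

Let $W(s):=e^{-1/s}$ for $s>0$ and $W(s):=0$ for $s\leq0$. If $D$ is a smooth positive function, then, for small $s$,
\begin{equation}\label{e:absorb}
D\,W(s)=W\Big(\frac{s}{1-s\log D}\Big).
\end{equation}
We say that the level $\mu_0$ is \emph{admissible} for $F$ if every critical point $\omega_0$ with $F(\omega_0)=\mu_0$ is the origin of a system of local coordinates $(s,\eta)$ in which
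\begin{equation}\label{e:admissible}
F-\mu_0=\pm\eta^2\qquad\text{or}\qquad F-\mu_0=\pm(\eta^2+W(s)).
\end{equation}
In the second case, we call $\omega_0$ an \emph{endpoint}. Regular values are admissible. An admissible level set has finitely many connected components, which we call \emph{level curves}. Each of them is a smooth closed curve, or a smooth compact arc joining two endpoints.

Our first result is an upper bound.

\begin{theo}[Regularity]\label{t:regularity}
Suppose that $\mu_0$ is admissible. Then the sequence $(u)$ is bounded in $L^p(\IS^2)$ for every $2\leq p<4$.
\end{theo}

The second one says that mass spreads along a whole level curve, even when this curve is made of fixed points of the Hamiltonian flow of $F$.

\begin{theo}[Propagation]\label{t:propagation}
Suppose that $\mu_0$ is admissible, and let $\Gamma$ be a connected component of $\{F=\mu_0\}$. Then the restriction of $\nu$ to $\Gamma$ is either zero or equivalent to arc length.
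\end{theo}

For regular values, Theorem~\ref{t:propagation} is contained in \cite{MR16}.

\subsection{Comparison with flat tori}

Near a critical level curve, we will reduce \eqref{e:eigen} to a one-dimensional Schr\"odinger equation modelled on $(hD_s)^2+W(s)$, at the energy $E=\pm(\mu-\mu_0)$. The transverse variable $\eta$ plays the role of a momentum, and its natural scale is $|E|^{1/2}$. A similar rescaling is used on flat tori near rational directions, at the scale $h$ in \cite{Ma10,AM14} and at intermediate scales in \cite{MR18}. We take from these works the distinction between a quantum regime, here $|E|\lesssim h^2$, and a classical one, here $E\gg h^2$. In our setting $E$ may tend to $0$ at any rate, and the turning point then approaches a point where $W$ is flat. Moreover, $L^p$ bounds cannot be read off from a limit measure. We will therefore work with the solutions of the differential equation themselves.

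\section{From Theorems~\ref{t:regularity} and~\ref{t:propagation} to Theorem~\ref{t:main}}\label{s:deduction}

\subsection{A geometric criterion}

\begin{theo}\label{t:criterion}
Suppose that all the levels of $F=\cI(V)$ are admissible. Then \eqref{e:upper} holds for every $2\leq p<4$. If in addition every level curve meets every great circle, then \eqref{e:lower} holds for every measurable set of positive area.
\end{theo}

\begin{proof}
Eigenspaces are finite dimensional, so a sequence violating \eqref{e:upper} must satisfy $\lambda\to+\infty$. After extraction, this contradicts Theorem~\ref{t:regularity}.

Let now $A$ be a Borel set of positive area, and suppose that $\int_A|u|^2\to0$ along a sequence. The nodal set of a nonzero eigenfunction has zero area \cite{Ch76}, so again $\lambda\to+\infty$. We extract as in Section~\ref{s:statements}. Since $|u|^2$ is bounded in $L^{3/2}$, we may suppose that it converges weakly in that space to some $\varrho$. By \eqref{e:limit}, $\int b\varrho\,dx=\int\cI(b)d\nu$ for smooth $b$, hence for bounded Borel $b$. Therefore
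$$0=\int_A\varrho\,dx=\int\cI(\mathbf{1}_A)\,d\nu.$$
By Theorem~\ref{t:propagation}, there is a level curve $\Gamma$ on which $\cI(\mathbf{1}_A)$ vanishes almost everywhere for arc length. This means that the preimage of $A$ under the projection
$$\{(\omega,x):\ \omega\in\Gamma,\ x\in\gamma_\omega\}\ni(\omega,x)\longmapsto x\in\IS^2$$
is a null set. This projection is a smooth map between surfaces, so it sends null sets to null sets. It is onto, because $x\in\gamma_\omega$ is equivalent to $\omega\in\gamma_x$, and $\Gamma$ meets $\gamma_x$. Hence $A$ is a null set, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:main}}

For $\omega=(\omega_1,\omega_2,\omega_3)\in\IS^2$, set
$$H:=\omega_2^2+W(\omega_3^2-1/2),\qquad D:=H+\omega_1^2,\qquad F_0:=H/D.$$
The function $D$ is positive on $\IS^2$, so $F_0$ is smooth and even, with values in $[0,1]$. Let us check that all its levels are admissible.

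The level $0$ consists of the two arcs $\{\omega_2=0,\ \omega_3^2\leq1/2\}$, one in each hemisphere $\{\pm\omega_1>0\}$. Near them, $F_0=\eta^2+D^{-1}W(\omega_3^2-1/2)$ with $\eta=D^{-1/2}\omega_2$, and \eqref{e:admissible} follows from \eqref{e:absorb}. The level $1$ is the circle $\{\omega_1=0\}$, and $1-F_0=(D^{-1/2}\omega_1)^2$. Finally, parametrize each open hemisphere by $(\omega_2,\omega_3)$ in the unit disc. The function
$$\frac{F_0}{1-F_0}=\frac{H}{1-\omega_2^2-\omega_3^2}$$
has positive radial derivative wherever $H>0$, and it tends to $+\infty$ at the boundary. So every value in $(0,1)$ is regular, and it has exactly one level curve in each open hemisphere.

We now twist this function. Let $R(\omega)$ be the image of $\omega$ under the rotation of angle $2\pi\omega_3^2$ about the third axis. Then $R$ is a diffeomorphism of $\IS^2$ with $R(-\omega)=-R(\omega)$, so $F_1:=F_0\circ R^{-1}$ is even and all its levels are admissible. Its zero set consists of two arcs $\pm\Gamma_0$, where $\Gamma_0$ contains the points
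$$(1,0,0),\qquad 2^{-1/2}(-1,0,1),\qquad 2^{-1/2}(-1,0,-1).$$
The origin is a convex combination of these points. As $\Gamma_0$ is connected, every linear form vanishes somewhere on it. In other words, every great circle $\gamma$ meets $\Gamma_0$, and also $-\Gamma_0$. Thus $R^{-1}(\gamma)$ is a closed curve which meets both arcs of $\{F_0=0\}$. In each closed hemisphere it contains a path from $\{F_0=0\}$ to $\{F_0=1\}$, so it meets every level curve of $F_0$. Equivalently, $\gamma$ meets every level curve of $F_1$.

By Funk's theorem, $\cI$ vanishes on odd functions and is a bijection of the space of smooth even functions \cite[App.~A]{Gu76}. Let $V_0$ be the even function with $\cI(V_0)=F_1$. Then $\cI(\epsilon V_0+V_1)=\epsilon F_1$ has the same level curves as $F_1$, and its levels are admissible by \eqref{e:absorb}. Theorem~\ref{t:main} now follows from Theorem~\ref{t:criterion}.\qed

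\subsection{The critical exponent $p=4$}

\begin{prop}\label{p:four}
If $\cI(V)$ is not constant, then \eqref{e:upper} fails for $p=4$.
\end{prop}

\begin{proof}
By Weinstein's theorem \cite{We77}, the distribution of the shifts $\mu$ in the $k$-th cluster converges to the image of the normalized area measure under $F$. We can thus choose a sequence for which $\mu_0$ is a regular value of $F$. Let $\Gamma$ be a level curve with $\nu(\Gamma)>0$, parametrized by arc length as $s\mapsto\omega(s)$. The map
$$(s,t)\longmapsto\cos t\;\omega(s)\wedge\dot\omega(s)+\sin t\;\dot\omega(s)$$
parametrizes $\gamma_{\omega(s)}$ for fixed $s$, and its Jacobian is $|\sin t|$. So the image $A_\delta$ of $\{|t|\leq\delta\}$ has area $\cO(\delta^2)$, while the quantum limit gives it mass at least $\nu(\Gamma)\delta/\pi$ by \eqref{e:limit}. If $(u)$ were bounded in $L^4$, this limit would have a density in $L^2$, and the mass of $A_\delta$ would be $o(\delta)$ by the Cauchy--Schwarz inequality.
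\end{proof}

\section{Proof of the microlocal statements}\label{s:proofs}

In this section, $(u)$ is a sequence as in Section~\ref{s:statements} and $\mu_0$ is admissible. Constants are independent of $h$, which is always supposed small enough.

\subsection{An equation on the circle}

Fix a direct orthonormal frame $(e_1,e_2,e_3)$ of $\IR^3$, and let $(Y_{lm})$ be the associated basis of spherical harmonics, with the Condon--Shortley signs. Let $\IT=\IR/2\pi\IZ$, with its normalized measure. We define an isometry
$$\cJ:L^2(\IS^2)\to L^2(\IT^2),\qquad\cJ Y_{lm}:=e^{i(l-k)t+im\varphi}.$$
It sends $\cH_k$ to functions of $\varphi$ only. We denote by $(\tau,z)$ the variables dual to $(t,\varphi)$, we set $\rho:=1+\tau$, and we write $\Op$ for the Weyl quantization. Functions on the space of geodesics are viewed as functions on $T^*\IT\cap\{|z|<1\}$ through
$$\omega(\varphi,z)=(\sqrt{1-z^2}\cos\varphi,\sqrt{1-z^2}\sin\varphi,z).$$
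When a symbol is only defined on an open set and its quantization is composed with a cutoff supported there, it is understood to be extended to a symbol with bounded derivatives.

The next statement is a form of the averaging method of \cite{We77,CdV79,Gu81}. What matters for us is that there is no term of order $h$, and that the term of order $h^2$ is pseudodifferential.

\begin{prop}\label{p:circle}
Let $\chi\in\mathcal{C}_c^\infty(-1,1)$. There exist $F_2\in\mathcal{C}_c^\infty(T^*\IT)$ and functions $f=\cJ\psi+\cO_{L^2(\IT)}(h)$ such that
\begin{equation}\label{e:circle}
\chi(hD_\varphi)\big(\Op(F+h^2F_2)-\mu\big)f=\cO_{L^2}(h^3).
\end{equation}
\end{prop}

\begin{proof}
Let $P_0:=h^{-2}\Op(\rho^2-1)$, so that $P_0\cJ=\cJ(-\Delta-k(k+1))$. Choose $\chi',\chi''\in\mathcal{C}_c^\infty(\{|z|<\rho\})$ with $\chi''(0,z)=\chi(z)$ and $\chi'=1$ near $\supp\chi''$. By Lemma~\ref{l:chart}, there are compactly supported symbols $v_0,v_2$, with $v_0$ real and supported in $\{|z|<\rho\}$, such that $P:=P_0+\Op(v_0+h^2v_2)$ satisfies
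$$(P-\mu)\cJ u=\cO_{L^2}(1),\qquad\chi'(hD)(P-\mu)\cJ u=\cO_{L^2}(h^3).$$
Moreover, the mean value $\bar v_0$ of $v_0$ with respect to $t$ equals $F$ when $\tau=0$ and $z$ is near $\supp\chi$. Let $g_0$ be the solution of $2\rho\,\partial_tg_0=v_0-\bar v_0$ with zero mean in $t$, and set $G:=\Op(g_0)$. Then $ih[G,P_0]=\Op(\bar v_0-v_0)$ exactly, and each further commutator with $ihG$ gains a factor $h^2$. Hence, for some symbol $v_3$,
$$e^{ihG}Pe^{-ihG}=P_0+\Op(\bar v_0+h^2v_3)+\cO(h^3).$$
Expanding the exponential, we also have $\chi''(hD)e^{ihG}(1-\chi'(hD))=\cO(h^3)$. So $\tilde u:=e^{ihG}\cJ u$ satisfies
$$\chi''(hD)\big(P_0+\Op(\bar v_0+h^2v_3)-\mu\big)\tilde u=\cO_{L^2}(h^3).$$
Let $f$ be the mean value of $\tilde u$ with respect to $t$. By \eqref{e:u-psi}, $\tilde u=\cJ\psi+\cO(h)$, so $f=\cJ\psi+\cO(h)$ and $\tilde u=f+\cO(h)$. Taking the mean value of the last equation gives \eqref{e:circle}, with $F_2=\bar v_3|_{\tau=0}$.
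\end{proof}

By Lemma~\ref{l:chart} and \eqref{e:toeplitz}, if $b\in\mathcal{C}^\infty(\IS^2)$ vanishes near $\pm e_3$, then
\begin{equation}\label{e:T-Op}
\cJ T(b)\psi=\Op(b)f+\cO_{L^2}(h).
\end{equation}
In particular, the semiclassical measure of $(f)$ coincides with $\nu$ on $\{|z|<1\}$.

\subsection{Reduction to an ordinary differential equation}\label{ss:ode}

Fix $\omega_0$ with $F(\omega_0)=\mu_0$. We call the frame \emph{adapted} if $e_1=\omega_0$ and if $e_2$ is not tangent to the level curve at $\omega_0$. In such a frame, $\omega_0$ is the point $(\varphi,z)=(0,0)$, and the level curve is locally a graph over $z$.

\begin{lemm}\label{l:normal}
In an adapted frame, and for $(\varphi,z,\mu)$ near $(0,0,\mu_0)$, one can write $F-\mu=\pm a^2q$, where $a(\varphi,z,\mu)>0$ is smooth and where $q$ has the following form. If $\omega_0$ is a regular point, then
$$q=\varphi-\beta(z,\mu).$$
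If $\omega_0$ is a critical point, then
$$q=(\varphi-\beta(z,\mu))^2-Q(z),\qquad Q(z)=c(z,\mu)\,(E-w(z)),\qquad E=\pm(\mu-\mu_0).$$
Here $\beta$ and $c>0$ are real and smooth, and $\beta(0,\mu_0)=0$. One has $w\equiv0$ unless $\omega_0$ is an endpoint, in which case $w=W\circ s_1$ with $s_1$ smooth, $s_1(0)=0$ and $s_1'(0)\neq0$.
\end{lemm}

\begin{proof}
The regular case follows from the implicit function theorem. In the critical case, we claim that
$$\pm(F-\mu_0)=\eta_1^2+w(z),\qquad\text{with }\partial_\varphi\eta_1\neq0.$$
This is clear if $\omega_0$ is not an endpoint. Otherwise, we use $(z,\eta)$ as coordinates. The function $\eta\mapsto\eta^2+W(s(z,\eta))$ has a nondegenerate minimum at a point $\eta_*(z)$, and the Morse lemma with a parameter gives the claim, with $w(z)$ the minimal value. Set $s_*(z):=s(z,\eta_*(z))$. From $2\eta_*=-W'(s_*)\partial_\eta s$ we get $\eta_*'(0)=0$, hence $s_*'(0)\neq0$, and also
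$$w=W(s_*)\Big(1+\tfrac14(\partial_\eta s)^2\,s_*^{-4}W(s_*)\Big).$$
The last factor is smooth and positive, so $w$ has the required form by \eqref{e:absorb}.

By the Malgrange preparation theorem \cite[Th.~7.5.5]{Ho83}, we have $\eta_1^2-e=a^2((\varphi-\beta)^2-U)$ for small $e$, with $\beta$ and $U$ smooth functions of $(z,e)$. For $e=0$ the left-hand side has a double zero, so $U=ec$ with $c$ smooth. Differentiating in $e$ at the origin gives $a^2c=1$ there. It remains to take $e=E-w(z)$.
\end{proof}

Choose $0<\delta'<1/8$ such that the lemma holds for $|\varphi|,|z|\leq3\delta'$. Then choose $0<\delta<\delta'/2$ so small that, in this square and for $|z|\leq2\delta$, the set $\{F=\mu_0\}$ lies in $\{|\varphi|<\delta'\}$. At an endpoint, we also require $s_1'\neq0$ on $J:=[-\delta,\delta]$. Let $\chi_1$ be a cutoff supported in the square and equal to $1$ for $|\varphi|,|z|\leq2\delta'$, and let $\kappa\in\mathcal{C}_c^\infty(-\pi,\pi)$ be equal to $1$ near $[-3\delta',3\delta']$. We apply Proposition~\ref{p:circle} with $\chi=1$ on $[-1/2,1/2]$, and we set
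$$g:=\kappa\Op(a\chi_1)f.$$
We view $g$ either as a function on $\IT$ or as a compactly supported function on $\IR$.

By \eqref{e:circle} and ellipticity, $f$ is microlocally $\cO(h^3)$ in the square outside $\{F=\mu_0\}$. So, over $|z|<2\delta$, the cutoffs only produce errors of size $\cO(h^3)$. In the Weyl product $a\,\sharp\,q\,\sharp\,a$, the terms of order $h$ cancel, since $a\{a,q\}+\{aq,a\}=0$. Composing \eqref{e:circle} on the left with a microlocal inverse of $\Op(a)$, we obtain, for $\chi_0\in\mathcal{C}_c^\infty(-2\delta,2\delta)$,
\begin{equation}\label{e:g}
\chi_0(hD_\varphi)\Op(q)g=h^2\chi_0(hD_\varphi)\Op(F_3)g+\cO_{L^2(\IR)}(h^3),
\end{equation}
where $F_3$ is compactly supported and smooth in $(\varphi,z,\mu)$. We now set
$$v(z):=(2\pi h)^{-1/2}\int_\IR e^{-iz\varphi/h}g(\varphi)d\varphi,\qquad y:=e^{-iB/h}v,\qquad B(z):=-\int_0^z\beta(z',\mu)dz'.$$
The functions $y$ are smooth on $J$ and bounded in $L^2(J)$. These transformations turn $\Op(\varphi-\beta)$ into $ih\partial_z$, and $\Op((\varphi-\beta)^2)$ into $-h^2\partial_z^2$. Hence \eqref{e:g} becomes
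\begin{equation}\label{e:first}
y'=\cO_{L^2(J)}(h)
\end{equation}
if $\omega_0$ is regular, and
\begin{equation}\label{e:second}
y''+h^{-2}Qy=r,\qquad r=\cO_{L^2(J)}(1),
\end{equation}
if $\omega_0$ is critical.

\subsection{Decomposition into atoms}\label{ss:atoms}

Fix $2\leq p<4$ and an integer $N\geq1$ such that
\begin{equation}\label{e:N}
(1/2+1/N)(p-2)<1.
\end{equation}
We write $\|\alpha\|_{BV}$ for the sum of the sup norm and of the total variation of $\alpha$. An \emph{$M$-atom} is a function $\mathbf{1}_I\,\alpha\,e^{iS/h}$, where $I\subset[-1/4,1/4]$ is an interval, $\alpha$ has bounded variation on $I$, and $S$ is real and smooth on $I$, with
\begin{equation}\label{e:atom}
\sup_I|S'|\leq M,\qquad|I|^N\sup_I|S^{(N+2)}|\leq M\big(1+\inf_I|S''|\big).
\end{equation}
Its \emph{weight} is $\|\alpha\|_{BV}(|I|+h)^{1/p}$. Condition \eqref{e:atom} is preserved by translation and by restriction to a subinterval. Up to increasing $M$, it is also preserved when one adds to $S$ a function which is bounded in $\mathcal{C}^{N+2}$.

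\begin{prop}\label{p:atoms}
There are constants $M$ and $C$ such that, on $[-\delta/2,\delta/2]$, the function $y$ is a finite sum of $M$-atoms of total weight at most $C$.
\end{prop}

\begin{proof}
In the case \eqref{e:first}, $y$ is bounded in $BV$, so it is a single atom with $S=0$. We turn to \eqref{e:second}, recalling that $E\to0$. Choose points $z_\pm$ with $\pm z_\pm\in[\delta/2,\delta]$ and $|y(z_\pm)|\leq C$.

\smallskip
\noindent\emph{Step 1: intervals where $Q\leq0$.} Suppose that $Q\leq0$ on $[z_0,z_+]$. On this interval,
$$y=y(z_0)\zeta_0+y(z_+)\zeta_1-\int K(\cdot,z')r(z')dz'.$$
Here $\zeta_0$ and $\zeta_1$ solve the homogeneous equation with boundary values $(1,0)$ and $(0,1)$, and $K$ is the Dirichlet Green function of $-\partial_z^2-h^{-2}Q$. By the maximum principle, these three functions take values in $[0,1]$. By convexity, $\zeta_0$ and $\zeta_1$ are monotone, and $K(\cdot,z')$ is monotone on each side of $z'$. Therefore
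\begin{equation}\label{e:forbidden}
\|y-y(z_0)\zeta_0\|_{BV[z_0,z_+]}\leq C.
\end{equation}
If $E<h^2$, we replace $E$ by $E-h^2$ and $r$ by $r-cy$. Then $Q\leq0$ on $J$, and the choice $z_0=z_-$ proves the proposition. From now on, $E\geq h^2$.

\smallskip
\noindent\emph{Step 2: the bulk.} Where $Q>0$, let $S$ be a primitive of $Q^{1/2}$ and write
$$y=\alpha_+e^{iS/h}+\alpha_-e^{-iS/h},\qquad\alpha_\pm:=\tfrac12e^{\mp iS/h}\big(y\mp ihQ^{-1/2}y'\big).$$
Differentiating and using \eqref{e:second}, we find
\begin{equation}\label{e:alpha}
|\alpha_\pm'|\leq hQ^{-1/2}|r|+\frac{|Q'|}{Q}\big(|\alpha_+|+|\alpha_-|\big).
\end{equation}
At an endpoint we may suppose that $s_1'>0$, after reflecting $z$. In all cases $w=0$ on $[-\delta,0]$. On this interval $\|y''\|_{L^2}\leq CEh^{-2}$, hence $\|y'\|_{L^2}\leq CE^{1/2}h^{-1}$ by interpolation. So $|\alpha_+|+|\alpha_-|\leq C$ at some point of $[-\delta,0]$. If $w\equiv0$, then \eqref{e:alpha} and Gronwall's lemma give $\|\alpha_\pm\|_{BV(J)}\leq C$, and we are done.

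Suppose now that $w=W\circ s_1$. For $z>0$, we have $(\log w)'\asymp z^{-2}$ and $|w^{(i)}|\leq C_iz^{-2i}w$. Define the turning point $z_E>0$ by $w(z_E)=E$, and set $\ell:=z_E^2\asymp|\log E|^{-2}$. Since $z^{-2i}w$ is increasing near $0$, we get, for $-\delta\leq z\leq z_E$ and $i\leq N+1$,
\begin{equation}\label{e:Q}
Q\asymp E\min\Big(1,\frac{z_E-z}{\ell}\Big),\qquad|Q^{(i)}|\leq CE\ell^{-i},
\end{equation}
and moreover $|Q'|\asymp E/\ell$ for $|z-z_E|\leq\ell$. On $I_0:=[-\delta,z_E-\ell]$, we have $Q\asymp E$, and $\int_{I_0}|Q'|/Q\leq C$ because $w$ is monotone. As before, $\|\alpha_\pm\|_{BV(I_0)}\leq C$. Condition \eqref{e:atom} holds on $I_0$, since $|S^{(N+2)}|\leq CE^{1/2}\ell^{-N-1}\leq C$.

\smallskip
\noindent\emph{Step 3: approaching the turning point.} Let $n\geq0$ be the smallest integer such that $2^{-3n}E\ell^2\leq h^2$, and set $d:=2^{-n}\ell$. Thus
\begin{equation}\label{e:n}
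2^{-n}Ed^2\leq h^2,\qquad\text{and}\qquad 2^{-n}Ed^2>h^2/8\quad\text{if }n\geq1.
\end{equation}
We have $d\geq h$: this follows from \eqref{e:n} if $n\geq1$, and from $\ell\geq E^{1/2}$ if $n=0$. For $1\leq j\leq n$, let
$$I_j:=(z_E-2^{1-j}\ell,\ z_E-2^{-j}\ell].$$
By \eqref{e:Q}, on $I_j$ we have $Q\asymp2^{-j}E$, $|Q^{(i)}|\leq CQ|I_j|^{-i}$ and $|Q'|\asymp Q|I_j|^{-1}$. It follows that $|I_j|^N\sup|S^{(N+2)}|\leq C\inf|S''|$, so \eqref{e:atom} holds on $I_j$.

To bound the amplitudes, we use the Liouville--Green quantity \cite[Ch.~6]{Ol74}
$$\cE:=\Big(|Q^{1/4}y|^2+h^2Q^{-1}\big|(Q^{1/4}y)'\big|^2\Big)^{1/2}.$$
With $Y=Q^{1/4}y$, equation \eqref{e:second} reads
$$(Q^{-1/2}Y')'+h^{-2}Q^{1/2}Y=Q^{-1/4}\big(r-(Q^{-1/4})''Y\big),$$
and therefore
$$|\cE'|\leq hQ^{-1/4}|r|+hQ^{-1/4}\big|(Q^{-1/4})''\big|\,\cE.$$
By \eqref{e:n}, $hQ^{-1/2}|I_j|^{-1}\leq C2^{3(j-n)/2}$ on $I_j$. This has two consequences on $I_1\cup\dots\cup I_n$. First, $\cE\asymp Q^{1/4}(|\alpha_+|+|\alpha_-|)$. Second, the integral of $hQ^{-1/4}|(Q^{-1/4})''|$ is bounded. In addition, $\int hQ^{-1/4}|r|\leq ChE^{-1/4}\leq CE^{1/4}$ by \eqref{e:Q} and the Cauchy--Schwarz inequality. Starting from the bound of Step~2 at $z_E-\ell$, Gronwall's lemma gives $\cE\leq CE^{1/4}$, that is, $|\alpha_\pm|\leq C2^{j/4}$ on $I_j$. Then \eqref{e:alpha} yields
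$$\|\alpha_\pm\|_{BV(I_j)}\leq C2^{j/4}+Ch(2^{-j}E)^{-1/2}|I_j|^{1/2}\leq C2^{j/4}.$$
The total weight of these atoms is at most $C\sum_j2^{j/4}2^{-j/p}$, which is bounded because $p<4$.

\smallskip
\noindent\emph{Step 4: the turning point and beyond.} By \eqref{e:Q} and \eqref{e:n}, $h^{-2}Q\leq Cd^{-2}$ on $[z_E-d,z_E]$. The previous steps thus give
$$|y|+d|y'|\leq C2^{n/4}$$
at $z_E-d$, and Gronwall's lemma extends this bound to $[z_E-d,z_E]$. On this interval, $y$ is an atom with $S=0$ and with weight at most $C2^{n/4}d^{1/p}\leq C$.

On $[z_E,z_+]$ we apply \eqref{e:forbidden} with $z_0=z_E$, and we are left with $y(z_E)\zeta_0$. If $n=0$, this function is bounded in $BV$. If $n\geq1$, then $w-E\geq C^{-1}2^{-n}E$ for $z\geq z_E+d$. By \eqref{e:n}, $-h^{-2}Q\geq c_0^2d^{-2}$ there, for some constant $c_0>0$. The maximum principle gives $\zeta_0(z)\leq e^{-c_0(z-z_E-d)/d}$. Cutting $[z_E,z_+]$ into intervals of length $d$ and using that $\zeta_0$ is monotone, we get atoms with $S=0$ and with total weight at most $C2^{n/4}d^{1/p}\leq C$.
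\end{proof}

\subsection{Proof of Theorem~\ref{t:regularity}}

By \eqref{e:u-psi}, it is enough to bound $\psi$. By \eqref{e:sup}, an element of $\cH_k$ which is $\cO_{L^2}(h)$ is bounded in $L^\infty$. Using a partition of unity, it therefore suffices to show that every $\omega_0\in\IS^2$ has a neighborhood such that $T(b)\psi$ is bounded in $L^p$ for each $b$ supported in it.

If $F(\omega_0)\neq\mu_0$, then $T(b)\psi=T(b/(F-\mu))T(F-\mu)\psi+\cO(h)=\cO_{L^2}(h)$ by \eqref{e:limit}.

Suppose that $F(\omega_0)=\mu_0$. Fix an adapted frame, and let $b$ be supported in
$$\cU:=\{|\varphi|<\delta',\ |z|<\delta/2\}.$$
Expand $b/a=\sum_jb_j(z)e^{ij\varphi}$, where $\|b_j\|_{\mathcal{C}^1}$ decays faster than any power of $|j|$, uniformly in $\mu$. By \eqref{e:T-Op},
$$\cJ T(b)\psi=\Op(b/a)g+\cO_{L^2}(h)=\sum_{|j|\leq1/(8h)}e^{ij\varphi}b_j(hD_\varphi)g+\cO_{L^2}(h).$$
The $m$-th Fourier coefficient of $g$ is $(h/2\pi)^{1/2}v(hm)$. Hence
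$$T(b)\psi=\sum_{|j|\leq1/(8h)}\Big(\frac{h}{2\pi}\Big)^{1/2}\sum_m(b_jv)(hm-hj)\,Y_{km}+\cO_{L^2}(h),$$
with a remainder in $\cH_k$. Recall that $v=e^{iB/h}y$, with $B$ bounded in $\mathcal{C}^\infty(J)$. By Proposition~\ref{p:atoms}, $(b_jv)(\cdot-hj)$ is a sum of $M'$-atoms of total weight at most $C\|b_j\|_{\mathcal{C}^1}$, with $M'$ independent of $j$ and $h$. Proposition~\ref{p:sums} then shows that $T(b)\psi$ is bounded in $L^p(\{|x\cdot e_3|\leq\sqrt3/2\})$.

Finally, choose $e_2$ and $e_3$ at an angle $\pi/4$ with the level curve at $\omega_0$. Both frames $(e_1,e_2,e_3)$ and $(e_1,e_3,-e_2)$ are then adapted. The bands $\{|x\cdot e_3|\leq\sqrt3/2\}$ and $\{|x\cdot e_2|\leq\sqrt3/2\}$ cover the sphere, so the intersection of the two neighborhoods $\cU$ has the required property.\qed

\subsection{Proof of Theorem~\ref{t:propagation}}

By Theorem~\ref{t:regularity}, the quantum limit charges no great circle. By \eqref{e:limit}, $\nu$ has no point masses, so it does not charge the endpoints. Since $\Gamma$ remains connected when its endpoints are removed, it suffices to prove the alternative near each of the other points $\omega_0\in\Gamma$.

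We use the notation of paragraph~\ref{ss:ode}. In $\cU$, the level set is the graph $\{\varphi=\beta(z,\mu_0)\}$, and the semiclassical measure of $(g)$ is a constant multiple of $a^2\nu$. The image of this measure under the projection on the $z$-axis is the weak limit of $|y|^2dz$ on $(-\delta/2,\delta/2)$. We have to show that this limit is either zero or equivalent to $dz$, and we are free to extract subsequences.

If $\omega_0$ is regular, then $y$ converges uniformly to a constant by \eqref{e:first}.

Suppose that $\omega_0$ is critical, so that $w\equiv0$, and set $U(z):=-F_3(\beta(z,\mu_0),z,\mu_0)$. Over $|z|<2\delta$, the symbol $F_3(\cdot,\cdot,\mu_0)+U$ vanishes on the support of the semiclassical measure of $(g)$. So \eqref{e:g} shows that $r=Uy+o_{L^2(J)}(1)$, that is,
$$y''+(\Lambda c-U)y=o_{L^2(J)}(1),\qquad\Lambda:=Eh^{-2}.$$
There are three regimes.

If $\Lambda\to-\infty$, we multiply the equation by $\chi^2\bar y$, with $\chi\in\mathcal{C}_c^\infty(-\delta,\delta)$ real, and we integrate by parts. This gives $|\Lambda|\int c\chi^2|y|^2\leq C$, so the limit is zero.

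If $\Lambda$ has a finite limit, then $y$ is bounded in $H^2(J)$, and it converges uniformly to a solution of a homogeneous linear equation of second order. Such a solution either vanishes identically or has isolated zeros.

If $\Lambda\to+\infty$, we use the amplitudes $\alpha_\pm$ from Step~2 above. They are bounded on $J$, and \eqref{e:alpha} gives
$$|\alpha_\pm'|\leq C\Lambda^{-1/2}|r|+C(|\alpha_+|+|\alpha_-|).$$
So they are bounded in $H^1(J)$ and converge uniformly to functions $\alpha_\pm^0$. By Gronwall's lemma, $|\alpha_+^0|+|\alpha_-^0|$ vanishes either everywhere or nowhere. Since $S'/h=(\Lambda c)^{1/2}$, the cross term $\alpha_+\bar\alpha_-e^{2iS/h}$ tends weakly to $0$. The limit is thus $(|\alpha_+^0|^2+|\alpha_-^0|^2)dz$, which concludes the proof.\qed

\appendix

\section{Oscillatory sums of spherical harmonics}\label{a:sums}

We keep the notation of paragraph~\ref{ss:atoms}. Let $(\vartheta,\phi)$ be the colatitude and the longitude of $x\in\IS^2$, and let $\Omega:=\{\sin\vartheta\geq1/2\}=\{|x_3|\leq\sqrt3/2\}$.

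\begin{prop}\label{p:sums}
If $v=\mathbf{1}_I\alpha e^{iS/h}$ is an $M$-atom, then
$$\Big\|h^{1/2}\sum_mv(hm)Y_{km}\Big\|_{L^p(\Omega)}\leq C\|\alpha\|_{BV}(|I|+h)^{1/p},$$
where $C$ only depends on $p$, $N$ and $M$.
\end{prop}

\begin{proof}
We first recall the asymptotics of $Y_{km}$ on $\Omega$ for $z=hm\in[-1/4,1/4]$. The function $\Theta(\vartheta)=(\sin\vartheta)^{1/2}e^{-im\phi}Y_{km}$ solves
$$h^2\Theta''+\Big(1-\frac{z^2-h^2/4}{\sin^2\vartheta}\Big)\Theta=0.$$
By \cite[14.5.1--2]{DLMF} and Stirling's formula, its Cauchy data are, up to $\cO(h)$,
$$\Theta(\tfrac\pi2)=\tfrac1\pi(1-z^2)^{-1/4}\cos\tfrac{\pi(k+m)}2,\qquad h\Theta'(\tfrac\pi2)=-\tfrac1\pi(1-z^2)^{1/4}\sin\tfrac{\pi(k+m)}2.$$
There is no turning point in $\Omega$, and the Liouville--Green approximation \cite[Ch.~6]{Ol74} gives, uniformly,
$$Y_{km}=\frac{e^{im\phi}}{\pi(\sin^2\vartheta-z^2)^{1/4}}\cos\Big(\frac{\Phi(\vartheta,z)}{h}+\frac{\pi(k+m)}{2}\Big)+\cO(h),$$
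where $\Phi(\vartheta,z):=\int_{\pi/2}^\vartheta(1-z^2/\sin^2\vartheta')^{1/2}d\vartheta'$.

We normalize $\|\alpha\|_{BV}=1$. The sum has at most $(|I|+h)/h$ terms, so the remainder contributes $\cO(h^{1/2}(|I|+h))$ in sup norm. Up to a translation in $\phi$, it remains to estimate, for each sign,
$$\Sigma(\vartheta,\phi):=h^{1/2}\sum_{z=hm\in I}\frac{\alpha(z)}{(\sin^2\vartheta-z^2)^{1/4}}\,e^{i(S(z)\pm\Phi(\vartheta,z))/h+im\phi}.$$
We split this sum according to the size of $\Psi:=S''\pm\partial_z^2\Phi$. Observe that
\begin{equation}\label{e:twist}
\partial_\vartheta\partial_z^2\Phi=-\frac{1}{\sin^2\vartheta}\Big(1-\frac{z^2}{\sin^2\vartheta}\Big)^{-3/2}\leq-1.
\end{equation}

For each $\vartheta$ and each $j\geq1$, there is a set $A_j(\vartheta)$, which is a union of $\cO(2^{j/N})$ intervals, such that
$$\{z\in I:|\Psi|\leq2^{-j-1}\}\subset A_j(\vartheta)\subset\{z\in I:|\Psi|\leq2^{-j}\}.$$
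Indeed, if $\inf_I|S''|\geq1+\sup|\partial_z^2\Phi|$, we take the empty set. Otherwise, \eqref{e:atom} gives $|I|^N|\partial_z^N\Psi|\leq C$. We can then cut $I$ into $\cO(2^{j/N})$ equal intervals, on each of which $\Psi$ is within $2^{-j-2}$ of its Taylor polynomial of degree $N-1$ in $z$. We let $A_j(\vartheta)$ be the set where this polynomial has modulus at most $3\cdot2^{-j-2}$.

With $A_0:=I$, these sets decrease with $j$. Let $\Sigma_j$ be the part of $\Sigma$ where $hm\in A_j\setminus A_{j+1}$. By \eqref{e:twist}, $\Sigma=\sum_{j\geq0}\Sigma_j$ almost everywhere.

We use van der Corput's inequality \cite[Ch.~V, \S4]{Zy59}: if $f$ is real, with $|f''|\geq\sigma>0$ on $[a,b]$, then
$$\Big|\sum_{a\leq m\leq b}e^{if(m)}\Big|\leq C\big(|f'(b)-f'(a)|+1\big)\big(\sigma^{-1/2}+1\big).$$
It applies on each of the $\cO(2^{j/N})$ intervals of $A_j\setminus A_{j+1}$, with $\sigma=2^{-j-2}h$ and $|f'(b)-f'(a)|\leq C$. After a summation by parts, we get
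$$\|\Sigma_j\|_{L^\infty(\Omega)}\leq C2^{j(1/2+1/N)}.$$
On the other hand, by \eqref{e:twist}, the set of $\vartheta$ such that a given point $hm$ lies in $A_j(\vartheta)$ has measure $\cO(2^{-j})$. Parseval's identity in $\phi$ thus gives
$$\|\Sigma_j\|_{L^2(\Omega)}^2\leq C2^{-j}(|I|+h).$$
Hence $\|\Sigma_j\|_{L^p(\Omega)}^p\leq C2^{j((1/2+1/N)(p-2)-1)}(|I|+h)$, and \eqref{e:N} allows us to sum over $j$.
\end{proof}

\section{Tools from semiclassical analysis}\label{a:calculus}

If $a$ is a symbol on $T^*\IT^d$ with bounded derivatives, and with Fourier coefficients $\hat a_n$ in the angles, its Weyl quantization acts on the exponentials $\mathbf{e}_n$, $n\in\IZ^d$, by
\begin{equation}\label{e:weyl}
\Op(a)\mathbf{e}_n=\sum_{n'}\hat a_{n'-n}\Big(h\frac{n+n'}{2}\Big)\mathbf{e}_{n'}.
\end{equation}
This is the Weyl quantization of $\IR^d$ acting on periodic functions. It obeys the usual $L^2$ bounds and composition formula, with remainders controlled by finitely many derivatives of the symbols \cite[Ch.~4--5]{Zw12}.

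On $\{|z|<\rho\}$, define an $\IR^3$-valued symbol $\mathbf{x}$ by
$$\mathbf{x}_1+i\mathbf{x}_2=-e^{i\varphi}\Big(\frac z\rho\cos t+i\sin t\Big),\qquad\mathbf{x}_3=\Big(1-\frac{z^2}{\rho^2}\Big)^{1/2}\cos t.$$
For $\rho=1$, the map $t\mapsto\mathbf{x}$ is a unit speed parametrization of $\gamma_{\omega(\varphi,z)}$. So the mean value of $b\circ\mathbf{x}$ with respect to $t$ is then $\cI(b)$.

\begin{lemm}\label{l:chart}
Let $b\in\mathcal{C}_c^\infty(\IR^3)$ and $\chi\in\mathcal{C}_c^\infty(\{|z|<\rho\})$. There is a symbol $b_2$ such that, on $L^2(\IS^2)$,
$$\chi(hD)\cJ\,b(x)=\chi(hD)\Op(b\circ\mathbf{x}+h^2b_2)\cJ+\cO(h^3).$$
Moreover, on $\cH_k$, one has $\chi(hD)\cJ T(b)=\chi(hD)\Op(b(\omega(\varphi,z)))\cJ+\cO(h)$.
\end{lemm}

\begin{proof}
The classical recurrence relations are
\begin{align*}
x_3Y_{lm}&=\sqrt{\tfrac{(l+1)^2-m^2}{4(l+1)^2-1}}\,Y_{l+1,m}+\sqrt{\tfrac{l^2-m^2}{4l^2-1}}\,Y_{l-1,m},\\
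(x_1+ix_2)Y_{lm}&=-\sqrt{\tfrac{(l+m+1)(l+m+2)}{4(l+1)^2-1}}\,Y_{l+1,m+1}+\sqrt{\tfrac{(l-m)(l-m-1)}{4l^2-1}}\,Y_{l-1,m+1}.
\end{align*}
By \eqref{e:weyl}, they say that, over compact subsets of $\{|z|<\rho\}$, the operators $x_3$ and $x_1+ix_2$ have the exact Weyl symbols
$$2\sqrt{\tfrac{\rho^2-z^2}{4\rho^2-h^2}}\cos t,\qquad e^{i\varphi}\Big(-\sqrt{\tfrac{(\rho+z)^2-h^2/4}{4\rho^2-h^2}}\,e^{it}+\sqrt{\tfrac{(\rho-z)^2-h^2/4}{4\rho^2-h^2}}\,e^{-it}\Big).$$
These are smooth functions of $h^2$, equal to $\mathbf{x}_3$ and $\mathbf{x}_1+i\mathbf{x}_2$ at $h=0$. Let $\tilde\chi\in\mathcal{C}_c^\infty(\{|z|<\rho\})$ be equal to $1$ near $\supp\chi$. Cutting off the above symbols outside a neighborhood of $\supp\tilde\chi$, we get, for $\theta\in\IR^3$, an operator $X=\Op(a+h^2a'+\cO(h^4))$ such that
$$\tilde\chi(hD)\big(X\cJ-\cJ\,\theta\cdot x\big)=0.$$
Its symbol is real and linear in $\theta$, and $a=\theta\cdot\mathbf{x}$ near $\supp\tilde\chi$.

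Since $\{e^{isa},a\}=0$, the composition formula gives, for $0\leq s\leq1$,
$$\Op(e^{isa})X=\Op\big(e^{isa}(a+h^2q_s)\big)+\cO(h^3\langle\theta\rangle^C),$$
where $q_s$ is a polynomial in $(s,\theta)$ whose coefficients are symbols. It follows that
$$Z(s):=\Op\Big(e^{isa}\Big(1+ih^2\int_0^sq_{s'}ds'\Big)\Big)$$
satisfies $Z'=iZX+\cO(h^3\langle\theta\rangle^C)$. Moreover, $\chi(hD)Z(s)(1-\tilde\chi(hD))=\cO(h^3\langle\theta\rangle^C)$. The derivative of $\chi(hD)Z(s)\cJ e^{-is\theta\cdot x}$ is therefore $\cO(h^3\langle\theta\rangle^C)$, and
$$\chi(hD)\cJ e^{i\theta\cdot x}=\chi(hD)Z(1)\cJ+\cO(h^3\langle\theta\rangle^C).$$
Integrating against $\check b(\theta)$ proves the first statement. The second one follows from the same argument on $\cH_k$, with $hL$ in place of $x$. Indeed,
$$L_3Y_{km}=mY_{km},\qquad(L_1+iL_2)Y_{km}=\big(h^{-2}-(m+1/2)^2\big)^{1/2}Y_{k,m+1},$$
so the exact Weyl symbol of $hL$ is $\omega(\varphi,z)$.
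\end{proof}

We end with the proof of \eqref{e:toeplitz}. The map $T$ is the Weyl functional calculus \cite{An69} of $hL$ on $\cH_k$. For complex $\theta$ one has $\|e^{ih\theta\cdot L}\|\leq e^{|\operatorname{Im}\theta|}$. By the Paley--Wiener theorem, $T$ is a distribution supported in the closed unit ball, so it extends to all smooth functions. It satisfies $T(b)^*=T(\bar b)$, and $T(\chi(e\cdot\omega))=\chi(he\cdot L)$ for $e\in\IR^3$ and $\chi\in\mathcal{C}^\infty(\IR)$. In particular, $T(1)=\mathrm{Id}$.

Next, $\|[h\theta\cdot L,h\theta'\cdot L]\|\leq h|\theta||\theta'|$ on $\cH_k$. Hence
$$e^{ih\theta\cdot L}e^{ih\theta'\cdot L}=e^{ih(\theta+\theta')\cdot L}+\cO(h|\theta||\theta'|),$$
which gives $T(b)T(b')=T(bb')+\cO(h)$. Since $T(|\omega|^2-1)=-h^2/4$, we get $T(b)=\cO(h)$ when $b$ vanishes on $\IS^2$.

Finally, taking the mean value in $t$ in Lemma~\ref{l:chart} gives
$$\chi(he_3\cdot L)\big(\Pi_kb(x)\Pi_k-T(\cI(b))\big)=\cO(h)$$
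for every frame and every $\chi\in\mathcal{C}_c^\infty(-1,1)$. By the product rule, $\chi(he_3\cdot L)$ can be replaced by $T(b')$ for any $b'$ vanishing near $\pm e_3$. A partition of unity then yields the last identity in \eqref{e:toeplitz}.

\end{document}
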